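\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bc}{\mathbf c}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\coker}{coker}

\title{\textbf{Vanishing Novikov--Shubin invariants for products of free groups and nonpositively curved cube complexes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
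\maketitle

\begin{abstract}
The Novikov--Shubin invariant of a matrix over a group ring is positive when the spectral mass near zero is bounded by a power law. Lott and L\"uck conjectured that this is always the case. Their conjecture holds for free and for abelian groups, and it fails for certain amenable groups of exponential growth. We show that it fails for direct products of free groups, and hence for right-angled Artin groups. We give an explicit injective matrix over the integral group ring of $\F_2^4\times\Z$ whose singular values in $(0,\eps]$ have mass at least $\exp(-C|\log\eps|^{2/3})$. From it we construct a compact nonpositively curved cube complex whose universal cover has a vanishing Novikov--Shubin invariant. The proof approximates long Jordan chains by rational functions of the generators, and controls the errors by rescaling along a filtration that is adapted to them.
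\end{abstract}

\section{Introduction}

A matrix $B$ over the integral group ring of a countable group $G$ acts as a bounded operator between finite sums of copies of $\ell^2(G)$. Examples are the adjacency operator of a Cayley graph and the cellular differentials $\partial_p$ of the universal cover of a finite complex. The spectral density function $F_B(\eps)$ is the von Neumann trace of the spectral projection of $|B|$ for the interval $[0,\eps]$. Its decay at the origin is measured by the Novikov--Shubin invariant
\begin{equation}\label{NS}
\alpha(B):=\liminf_{\eps\downarrow0}\frac{\log\big(F_B(\eps)-F_B(0)\big)}{\log\eps}\in[0,\infty],
\end{equation}
which we set to $\infty$ when there is a spectral gap. For a finite connected complex $\sZ$ the numbers $\alpha_p(\sZ):=\alpha(\partial_p)$ are homotopy invariants. They go back to \cite{NS}, and we refer to \cite[Chapter 2]{LuckBook} for their theory.

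Lott and L\"uck conjectured that these invariants are always positive \cite[Conjectures 7.1 and 7.2]{LL}. Positivity holds for all matrices over virtually abelian groups \cite{Lott} and virtually free groups \cite{Sauer}. Related regularity results for polynomials in noncommuting random variables were proved in \cite{SS,BM}. In general the conjecture is false. Grabowski \cite{Grabowski} constructed group ring elements whose spectral mass decays only like a power of $1/|\log\eps|$, and described an example over a wreath product found with Vir\'ag. Kotowski and Vir\'ag \cite{KV} obtained such decay for lamplighter groups and for lattices in Sol. The groups in these two papers are amenable and of exponential growth. They contain a large abelian subgroup, and Fourier transform over this subgroup turns the operator into a one-dimensional operator in a random environment.

In this work we consider direct products of free groups. They are the simplest right-angled Artin groups beyond the free and the free abelian ones, and all their amenable subgroups are finitely generated abelian. For right-angled Artin groups the atom $F_B(0)$ is known to be an integer \cite{LOS}. The mass next to the atom is $O(1/|\log\eps|)$ by \cite{Luck94}, and \cite{Bordenave} gives logarithmic bounds throughout the spectrum for a class of operators on these groups. To our knowledge it has been open whether a power law bound always holds. Our main result is that it does not. In particular, the class of groups that satisfy the positivity conjecture is not closed under direct products.

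After the first counterexamples it was suggested that the conjecture might survive for closed aspherical manifolds \cite[Section 16]{LuckSurvey}. Our second result shows that for finite complexes even nonpositive curvature, which is stronger than asphericity, does not force positivity.

As in \cite{Grabowski}, the small singular values come from long chains. If $U$ is a nilpotent shift of length $N$, then $1-\Lambda U$ has a singular value of order $\Lambda^{1-N}$ for large $\Lambda$. We construct such chains on subspaces of dimension $2^{-O(N)}$, but only with accuracy $2^{-O(N)}$. An arbitrary error of this size would couple the two ends of the chain and destroy the small singular value. To prevent this we take $U=S_1\otimes S_1^*+S_2\otimes S_2^*$, where $S_1,S_2$ are the shifts on a rooted binary tree. Each step moves one letter from the second tensor factor to the first. The two ends of the chain then have the shapes $\C\otimes\C^{2^N}$ and $\C^{2^N}\otimes\C$, and an elementary tensor couples them with rank at most one out of $2^N$.

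We exploit this through a similarity transformation with geometric weights. Weights that are monotone along a block triangular form also determine the singularity exponents of block random matrices \cite{KR}, where the number of levels is bounded by the number of blocks. Here the number of levels is unbounded, and the filtration has to be enlarged to absorb the errors. We show that the enlargement costs a negligible fraction of the dimension.

\bigskip\noindent
{\bf Notation}: We write $\F_n$ for the free group of rank $n$ and $L(G)$ for the group von Neumann algebra, with trace $\tau$. The relation $x\lesssim y$ means $x\le Cy$ with an absolute constant $C$, and $x\sim y$ means $x\lesssim y\lesssim x$. For an operator $x$ we denote by $\ran x$ its range projection, and we set
\[
\rk x:=\tau(\ran x),\qquad \nu(x):=\tau\big(|x|^{1/4}\big).
\]
Projections are identified with their ranges, and dimension means von Neumann dimension. The properties of $\nu$ that we use, in particular its subadditivity, are listed in Appendix~\ref{app:facts}.

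\section{Main results}

Let $\Gamma$ be the direct product of the free group on $a,g_1,g_2$ and the free group on $b,u_1,u_2$, and let $\cM:=L(\Gamma)$. For a parameter $\sigma>0$ we put $\lambda:=\sigma^{100}$ and define
\[
\phi(\zeta):=\Big(\frac{\lambda^2}{\lambda^2+2-\zeta-\zeta^{-1}}\Big)^4\quad(|\zeta|=1),\qquad
K:=\Big(1-\frac{g_1u_1+g_2u_2}{4}\Big)^{-1}.
\]
Note that $2-\zeta-\zeta^{-1}=|1-\zeta|^2$, so $0\le\phi\le1$. Moreover $\|K\|\le2$. The operator that we study is
\begin{equation}\label{defT}
T_\sigma:=1-\frac1\sigma\sum_{i=1}^2X_i\otimes X_i^*\in\cM\,\bar\otimes\,\cM,\qquad
X_i:=g_i\,\phi(b)\,K\,\phi(a)\,K^*\,\phi(b).
\end{equation}
It has superpolynomially small singular values on a subspace whose dimension is polynomial in $\sigma$.

\begin{proposition}\label{prp:main}
For every sufficiently large integer $k$ and every $\sigma\in I_k:=[2^{-4k^2-k-1},2^{-4k^2-k}]$,
\[
F_{T_\sigma}\big(2^{5k^2-k^3}\big)\ge\sigma^{400}.
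\]
\end{proposition}

We now substitute $\sigma=2-z-z^{-1}$, where $z$ generates a central copy of $\Z$. Then \eqref{defT} becomes a single rational expression in the generators of $\Gamma\times\Gamma\times\Z$, which is a subgroup of $\F_2^4\times\Z$. Its linearization is a matrix $\bT$ over the integral group ring, written out in Appendix~\ref{app:lin}.

\begin{theorem}\label{thm:matrix}
The square matrix $\bT$ over $\Z[\F_2^4\times\Z]$ is injective on $\ell^2$, and there is a constant $C>0$ such that
\[
F_{\bT}(\eps)\ge\exp\big(-C|\log\eps|^{2/3}\big)
\]
for all sufficiently small $\eps>0$. In particular, $\alpha(\bT)=0$.
\end{theorem}

Spectral density functions do not change when the group is enlarged. This gives the following corollary. For the braid groups, recall that the pure braid group on three strands is $\F_2\times\Z$.

\begin{corollary}
The positivity conjecture fails over every group that contains $\F_2^4\times\Z$. This includes $\F_2^5$, every product of five hyperbolic surface groups, and the braid groups on at least twelve strands.
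\end{corollary}

The theorem also has a meaning for random matrices. Take nine independent Haar unitary matrices of size $n$. Let two of them act on each of the first four legs of $(\C^n)^{\otimes5}$, let the ninth act on the last leg, and substitute them for the generators in $\bT$. By asymptotic freeness \cite{Voiculescu}, the expected singular value distribution converges to a measure whose distribution function is a constant multiple of $F_{\bT}$. This limit has no atom at zero, but it is not H\"older continuous there with any exponent.

Theorem~\ref{thm:matrix} concerns a matrix that we are free to choose. The next theorem concerns the differentials of a classifying space, and hence an invariant of the group itself.

\begin{theorem}\label{thm:complex}
There is a finite connected nonpositively curved cube complex $\sZ$, contained in a product of seven graphs, with $\alpha_7(\sZ)=0$.
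\end{theorem}

The lower bound in Theorem~\ref{thm:matrix} is smaller than the inverse logarithmic bounds of \cite{Grabowski,KV}. What is new is the class of groups. We do not claim that the exponent $2/3$, the number of free factors or the dimension seven is optimal, and the complex $\sZ$ is not a manifold.

\section{Small singular values of the operator $T_\sigma$}

Throughout this section $k$ is sufficiently large and $\sigma\in I_k$. We set
\[
N:=k^2,\qquad L:=10N,\qquad q:=\tfrac1{16}.
\]
Then $\lambda\le2^{-400N}$ and $q^{1/4}=\frac12$. The letters $w,w'$ denote words in the alphabet $\{1,2\}$, including the empty word $\emptyset$. The length of $w$ is $|w|$, and $g_w$, $u_w$ are the corresponding products of generators. We use the commuting operators
\begin{gather*}
t:=\phi(a)\phi(b)^2,\qquad p_a:=\ind\big(|1-a|\le\lambda^{1/2}\big),\\
e:=\ind\big(|1-a|\le2^k\lambda\big)\,\ind\big(|1-b|\le2^k\lambda\big),\qquad e_0:=\ind\big(t\ge\tfrac14\big).
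\end{gather*}
The joint distribution of $a$ and $b$ is the Haar measure on the torus. Therefore
\begin{equation}\label{traces}
e_0\le e\le p_a,\qquad \tau(e_0)\sim\lambda^2,\qquad \tau(e)\sim4^k\lambda^2,\qquad\tau(p_a)\sim\lambda^{1/2}.
\end{equation}
Integrating $\phi^{1/4}=\lambda^2/(\lambda^2+|1-\zeta|^2)$ gives
\begin{equation}\label{tails}
\nu(\phi(a))\lesssim\lambda,\qquad \nu\big(\phi(a)\ind(|1-a|>r)\big)\lesssim\lambda^2/r\qquad(r>0),
\end{equation}
and the same bounds hold for $b$.

The first lemma shows that $X_1,X_2$ are close to weighted shifts on a binary tree of depth $L$.

\begin{lemma}\label{lmm:tree}
There are $v_w\in\cM$, $|w|\le L$, with $v_w^*v_{w'}=\delta_{ww'}p_a$ and the following property. If
\[
A_i:=\sum_{|w|<L}q^{|w|}\,v_{iw}\,te\,v_w^*,\qquad B_i:=\sum_{|w|<L}q^{|w|}\,v_{iw}\,t(1-e)\,v_w^*,
\]
then $X_i=A_i+B_i+E_i+E_i'$ for $i=1,2$, where
\begin{equation}\label{errors}
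\nu(A_i)\lesssim L\lambda^2,\qquad\nu(B_i)\lesssim L2^{-k}\lambda^2,\qquad\nu(E_i)\le2^{-N}\lambda^2,\qquad\|E_i'\|\le2^{-9N}.
\end{equation}
\end{lemma}

The proof needs the near orthogonality of the translates of a small spectral projection. This is a standard estimate in the style of Powers \cite{Powers}.

\begin{lemma}\label{lmm:overlap}
If $p$ is a spectral projection of $a$ and $1\ne g\in\langle g_1,g_2\rangle$, then $\|pgp\|\le2\tau(p)^{1/2}$.
\end{lemma}

\begin{proof}
We work on $\ell^2(\langle a,g_1,g_2\rangle)$. Let $Q$ project onto the span of the reduced words that begin with a nonzero power of $a$. The remaining words lie in distinct right cosets of $\langle a\rangle$. Hence $(1-Q)p(1-Q)=\tau(p)(1-Q)$, and so $\|(1-Q)p\|=\tau(p)^{1/2}$. Since $QgQ=0$, we have $pgp=p(1-Q)gp+pQg(1-Q)p$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:tree}]
Consider the row $\mathbf r=(g_wp_a)_{|w|\le L}$. The diagonal entries of $\mathbf r^*\mathbf r$ equal $p_a$. By Lemma~\ref{lmm:overlap} the other entries have norm $\lesssim\lambda^{1/4}$. As a matrix over $p_a\cM p_a$, it therefore differs from the identity by $O(2^L\lambda^{1/4})$, which is small. Let $(v_w):=\mathbf r(\mathbf r^*\mathbf r)^{-1/2}$. Then $v_w^*v_{w'}=\delta_{ww'}p_a$ and
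\begin{equation}\label{vw}
\|v_w-g_wp_a\|\lesssim2^L\lambda^{1/4}.
\end{equation}
By \eqref{tails} we have $\nu(t)\lesssim\lambda^2$ and $\nu(t(1-e))\lesssim2^{-k}\lambda^2$. The bounds on $A_i$ and $B_i$ follow, because $\sum_{|w|<L}q^{|w|/4}=L$.

Next we truncate the Neumann series of $K$ to $K_L:=\sum_{|w|<L}4^{-|w|}g_wu_w$. Then $\|K_L\|\le2$ and $\|K-K_L\|\le2^{1-L}$. Hence
\[
X_i=\sum_{|w|,|w'|<L}4^{-|w|-|w'|}\,\big(g_{iw}\phi(a)g_{w'}^{-1}\big)\big(\phi(b)u_wu_{w'}^{-1}\phi(b)\big)+E_i',
\]
with $\|E_i'\|\le2^{3-L}\le2^{-9N}$. The two brackets belong to different factors of $\Gamma$.

Suppose that $w\ne w'$, so that $u:=u_wu_{w'}^{-1}\ne1$. Define $p_b$ in the same way as $p_a$. Lemma~\ref{lmm:overlap} for the second factor and \eqref{tails} give
\[
\nu\big(\phi(b)u\phi(b)\big)\le2\nu\big(\phi(b)(1-p_b)\big)+\|p_bup_b\|^{1/4}\nu(\phi(b))\lesssim\lambda^{1+1/16}.
\]
Thus each term with $w\ne w'$ has $\nu\lesssim\lambda^{2+1/16}$. The term with $w=w'$ is $q^{|w|}g_{iw}tg_w^{-1}$. By \eqref{tails} and \eqref{vw},
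\[
\nu\big(g_{iw}tg_w^{-1}-v_{iw}tv_w^*\big)\lesssim\nu\big(t(1-p_a)\big)+(2^L\lambda^{1/4})^{1/4}\nu(t)\lesssim2^{L/4}\lambda^{2+1/16}.
\]
Summing these estimates, we find that $E_i:=X_i-A_i-B_i-E_i'$ satisfies
\[
\nu(E_i)\lesssim4^L\lambda^{2+1/16}\le2^{20N-25N}\lambda^2.\qedhere
\]
\end{proof}

The levels of the tree are the mutually orthogonal projections
\[
P_j:=\sum_{|w|=j}v_wev_w^*,\qquad \tau(P_j)=2^j\tau(e),\qquad0\le j\le L.
\]
We write $P_{\le j}:=P_0+\dots+P_j$. By construction,
\begin{equation}\label{levels}
A_i=\sum_{j<L}P_{j+1}A_iP_j,\qquad\|P_{j+1}A_iP_j\|\le q^j,\qquad B_i^*P_j=0.
\end{equation}
Conjugation with the weight $2^{-kj}$ on level $j$ would divide $A_i$ by $2^k$. However, it could multiply the errors by $2^{kL}$, which is far too large. We therefore modify the levels so that the errors descend by at most $3k$ of them.

\begin{proposition}[Rescaling]\label{prp:rescaling}
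There are a positive invertible $W\in\cM$ and a projection $V\in\cM$ commuting with $W$ such that
\begin{equation}\label{Wprop}
WP_0=P_0,\qquad\|W(1-V)\|\le2^{-kN},\qquad V\ge P_{\le N-1},\qquad\tau(V-P_{\le N-1})\lesssim2^{N-k}\lambda^2.
\end{equation}
Moreover $2^kWX_iW^{-1}=A_i+R_i+R_i'$ for $i=1,2$, where
\begin{equation}\label{Rprop}
\nu(R_i)\le2^{-k/5}\lambda^2,\qquad\|R_i'\|\le2^{-5N},\qquad\|A_i+R_i\|\le2^{4N}.
\end{equation}
\end{proposition}

\begin{proof}
Set $V_j:=0$ for $j<0$ and $V_j:=1$ for $j>L$. For $0\le j\le L$ define recursively
\begin{equation}\label{defV}
V_j:=P_{\le j}\ \vee\ \bigvee_{i=1}^2\ran\big((A_i+B_i)^*V_{j-2}\big)\ \vee\ \bigvee_{i=1}^2\ran\big((E_i+E_i')^*V_{j-3k}\big).
\end{equation}
By induction the projections $V_j$ increase with $j$. Let $d_j:=\tau(V_j-P_{\le j})$ for $0\le j\le L$, and let $d_j:=0$ for $j<0$. By \eqref{levels}, $(A_i+B_i)^*$ maps $P_{\le j-2}$ into $P_{\le j}$. Counting dimensions in \eqref{defV} therefore gives
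\[
d_j\le2d_{j-2}+2\big(d_{j-3k}+2^{j-3k+1}\tau(e)\big).
\]
Since $8+32\cdot2^{-3k}+4\le16$, induction and \eqref{traces} yield
\begin{equation}\label{dj}
d_j\le16\cdot2^{j-3k}\tau(e)\lesssim2^{j-k}\lambda^2.
\end{equation}
We now define
\[
Q_j:=V_j-V_{j-1},\qquad W:=\sum_{j=0}^{L+1}2^{-kj}Q_j,\qquad V:=V_{N-1}.
\]
All statements in \eqref{Wprop} follow.

To estimate the conjugated operators we introduce the linear maps
\[
\Psi_d(x):=\sum_{\substack{0\le j,m\le L+1\\ m\le j+d}}2^{k(m-j)}Q_jxQ_m.
\]
Estimating term by term, we have
\begin{equation}\label{Psi}
\|\Psi_d(x)\|\lesssim L^22^{kd}\|x\|,\qquad\nu(\Psi_d(x))\lesssim L^22^{kd/4}\nu(x).
\end{equation}
Suppose that $x^*$ maps $V_j$ into $V_{j+d}$ for all $j$. Then $Q_jxQ_m=0$ for $m>j+d$, and so $WxW^{-1}=\Psi_d(x)$. Thus \eqref{defV} implies
\begin{equation}\label{conj}
WX_iW^{-1}=\Psi_2(A_i+B_i)+\Psi_{3k}(E_i+E_i')=\Psi_{3k}(X_i).
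\end{equation}

It remains to compare the new levels with the old ones. Let $P_j':=P_j\wedge(1-V_{j-1})$. Then $P_j'\le Q_j$. Since $P_j$ is orthogonal to $P_{\le j-1}$, we also have $\tau(P_j-P_j')\le d_{j-1}$. The operator $A_i^\circ:=\sum_{j<L}P_{j+1}'A_iP_j'$ satisfies $2^k\Psi_2(A_i^\circ)=A_i^\circ$. The difference $P_{j+1}A_iP_j-P_{j+1}'A_iP_j'$ has norm at most $2q^j$ and rank at most $d_j+d_{j-1}$. Hence, by \eqref{dj},
\[
\nu(A_i-A_i^\circ)\lesssim\sum_{j<L}2^{-j}(d_j+d_{j-1})\lesssim L2^{-k}\lambda^2.
\]
By \eqref{conj}, the required decomposition holds with
\[
R_i:=A_i^\circ-A_i+2^k\Psi_2(A_i-A_i^\circ+B_i)+2^k\Psi_{3k}(E_i),\qquad R_i':=2^k\Psi_{3k}(E_i').
\]
From \eqref{errors}, \eqref{Psi}, \eqref{conj} and $\|X_i\|\le4$ we get
\begin{gather*}
\nu(R_i)\lesssim\big(L^32^{-k/4}+L^22^{(k-N)/4}\big)\lambda^2,\\
\|R_i'\|\lesssim L^22^{k-6N},\qquad\|2^kWX_iW^{-1}\|\lesssim L^22^{k+3N}.
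\end{gather*}
As $L=10k^2$, these bounds imply \eqref{Rprop} for large $k$.
\end{proof}

We apply this similarity in the first tensor factor only. Let
\[
\widehat W:=W\otimes1,\qquad\theta:=\frac{2^{-k}}\sigma\in[2^{4N},2^{4N+1}],\qquad T^\circ:=1-\theta\sum_{i=1}^2A_i\otimes A_i^*.
\]

\begin{corollary}\label{crl:perturbation}
We have $\widehat WT_\sigma\widehat W^{-1}=T^\circ+H+H'$ with $\|H\|\lesssim2^{-k/5}$ and $\rk H'\le2^{N-k/10}\lambda^4$.
\end{corollary}

\begin{proof}
The difference $T^\circ-\widehat WT_\sigma\widehat W^{-1}$ equals
\[
\theta\sum_{i=1}^2\Big(R_i'\otimes X_i^*+(A_i+R_i)\otimes(E_i')^*\Big)+\theta\sum_{i=1}^2\Big(R_i\otimes(A_i+B_i+E_i)^*+A_i\otimes(B_i+E_i)^*\Big).
\]
By \eqref{errors} and \eqref{Rprop}, the first part has norm $\lesssim2^{-N}$. Since $\nu$ is multiplicative on tensor products and $\theta^{1/4}\sim2^N$, the second part has $\nu\lesssim L2^{N-k/5}\lambda^4$. We split the second part by \eqref{cheb} at the threshold $2^{-k/5}$. The piece above the threshold has rank $\lesssim L2^{N-3k/20}\lambda^4$.
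\end{proof}

The model operator $T^\circ$ is a direct integral of Jordan chains, so it can be inverted explicitly. We delete the equations on level zero of the first factor by means of the projection $\Pi$, and prescribe data on level $N$ by means of the projection $\Omega$:
\[
\Pi:=(1-P_0)\otimes1,\qquad\Omega:=\Big(\sum_{|w|=N}v_we_0v_w^*\Big)\otimes v_\emptyset e_0v_\emptyset^*.
\]
This is the usual Grushin problem for a Jordan block, cf.\ \cite{SZ}. Note that $\Omega\le P_N\otimes P_0$ and $\tau(\Omega)\sim2^N\lambda^4$.

\begin{lemma}\label{lmm:model}
There are $Y,J\in\cM\,\bar\otimes\,\cM$ with $\|Y\|\le2L+1$ and $\|J\|\le1$ such that
\[
\Pi T^\circ Y=\Pi,\qquad\Pi T^\circ\sum_{r=0}^NJ^r\Omega=0,
\]
and $J^r$ maps $\Omega$ into $P_{N-r}\otimes P_r$ for $0\le r\le N$.
\end{lemma}

\begin{proof}
Put $S_i:=\sum_{|w|<L}v_{iw}ev_w^*$ and $D:=\sum_{|w|\le L}q^{|w|}v_w\,te\,v_w^*$. Then $A_i=S_iD$ and $DS_i=qS_iD$. It follows that
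\[
T^\circ=1-Us,\qquad U:=\sum_{i=1}^2S_i\otimes S_i^*,\qquad s:=16\,\theta\,D\otimes D.
\]
The positive operator $s$ commutes with $U$, with $\Pi$ and with all $P_j\otimes P_l$. The operator $U$ is a partial isometry. It maps $P_j\otimes P_l$ onto $P_{j+1}\otimes P_{l-1}$ for $j<L$ and $l\ge1$, and it vanishes on the orthogonal complement of these spaces. In particular $U^{L+1}=0$ and $U\Omega=0$.

On $P_j\otimes P_l$ we have $s\le32\cdot16^{N-j-l}$. Hence $\chi:=\ind(s\ge1)$ is supported on the spaces $P_j\otimes P_l$ with $j+l\le N+1$. Since $N+1<L$, this gives $UU^*\chi=\Pi\chi$. The projection $\Omega$ commutes with $s$, and $s\ge\theta q^N\ge1$ on $\Omega$ by the definition of $e_0$. Thus $\Omega\le\chi$.

Let $J:=s^{-1}\chi U^*$. This is a contraction with $J^L=0$, and it has the stated mapping property. From $UsJ=\Pi\chi$ we obtain the telescoping identity
\begin{equation}\label{telescope}
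\Pi T^\circ\sum_{r=1}^nJ^r=\Pi(J^n-\chi),\qquad n\ge1.
\end{equation}
We define
\[
Y:=\sum_{r=0}^L(Us)^r(1-\chi)-\sum_{r=1}^LJ^r.
\]
Each summand is a contraction. Applying $T^\circ$ to the first sum gives $1-\chi$, so \eqref{telescope} with $n=L$ shows that $\Pi T^\circ Y=\Pi$. Finally $T^\circ\Omega=\Omega=\chi\Omega$. Hence \eqref{telescope} with $n=N$ gives $\Pi T^\circ\sum_{r=0}^NJ^r\Omega=\Pi J^N\Omega=0$.
\end{proof}

We can now produce the approximate kernel of $T_\sigma$. We solve the perturbed equation on all levels except level zero. Undoing the similarity then enlarges the solution by $2^{kN}$ and leaves the residual unchanged.

\begin{proof}[Proof of Proposition~\ref{prp:main}]
For a vector $\omega$ in the range of $\Omega$ set
\[
\eta_0:=\sum_{r=0}^NJ^r\omega,\qquad\eta:=(1+YH)^{-1}\eta_0,\qquad\xi:=\widehat W^{-1}\eta.
\]
We have $\|YH\|\lesssim L2^{-k/5}$ and $\|\eta_0\|\le(N+1)\|\omega\|$. For large $k$ the inverse therefore exists and $\|\eta-\eta_0\|\le\frac12\|\omega\|$. By Lemma~\ref{lmm:model},
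\begin{equation}\label{residual}
\Pi(T^\circ+H)\eta=\Pi T^\circ(1+YH)\eta=\Pi T^\circ\eta_0=0.
\end{equation}

We restrict $\omega$ to the subspace $\mathcal K$ defined by the two conditions
\[
H'\eta=0,\qquad(V\otimes1)\omega=0.
\]
The first condition has codimension at most $2^{N-k/10}\lambda^4$. On the range of $\Omega$, the operator $V\otimes1$ agrees with $(V-P_{\le N-1})\otimes v_\emptyset e_0v_\emptyset^*$. By \eqref{Wprop}, the second condition thus has codimension $\lesssim2^{N-k}\lambda^4$. Since $\tau(\Omega)\sim2^N\lambda^4$, the dimension of $\mathcal K$ is at least $\frac12\tau(\Omega)\ge\lambda^4$.

Let $\omega\in\mathcal K$. For $r\ge1$ the vector $J^r\omega$ lies in $P_{\le N-1}\otimes1$, and hence in $V\otimes1$. Therefore $((1-V)\otimes1)\eta_0=\omega$, and \eqref{Wprop} gives
\[
\|\xi\|\ge2^{kN}\big\|((1-V)\otimes1)\eta\big\|\ge2^{kN-1}\|\omega\|.
\]
On the other hand, $\widehat WT_\sigma\xi=(T^\circ+H)\eta$ by Corollary~\ref{crl:perturbation}. By \eqref{residual} this vector lies in $P_0\otimes1$, where $\widehat W$ is the identity. As $\|T^\circ\|\le1+2\theta$, we conclude that
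\[
\|T_\sigma\xi\|=\|(T^\circ+H)\eta\|\lesssim N2^{4N}\|\omega\|.
\]
Thus $\|T_\sigma\xi\|\le2^{5N-kN}\|\xi\|$ for large $k$. The map $\omega\mapsto\xi$ is given by an element of $\cM\,\bar\otimes\,\cM$ and is bounded below on $\mathcal K$. Its image is therefore a closed subspace of dimension at least $\lambda^4=\sigma^{400}$, and \eqref{minmax} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
We first show that $T_\sigma$ is injective for every $\sigma>0$. For $|\zeta|=1$ there is a trace preserving automorphism of $\cM$ that fixes $a,b$ and sends $g_i\mapsto\zeta g_i$ and $u_i\mapsto\bar\zeta u_i$. It fixes $K$, so it multiplies $X_i$ by $\zeta$. Apply it in the first tensor factor. It follows that the eigenspaces of $\sum_iX_i\otimes X_i^*$ for all eigenvalues of modulus $\sigma$ have the same dimension. Eigenspaces for distinct eigenvalues are linearly independent, so their dimensions add up to at most one. The common dimension is therefore zero.

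By Lemma~\ref{lmm:lin}, $\bT$ is injective. The set of $z$ on the unit circle with $|1-z|^2\in I_k$ has measure $\gtrsim2^{-(4k^2+k)/2}$. Hence Lemma~\ref{lmm:lin} and Proposition~\ref{prp:main} give
\[
F_{\bT}\big(2^{5k^2-k^3}\big)\ge2^{-C'k^2}
\]
for all large $k$, with an absolute constant $C'$. Given a small $\eps$, take the least $k$ with $2^{5k^2-k^3}\le\eps$. Then $k\sim|\log\eps|^{1/3}$, and the theorem follows from the monotonicity of $F_{\bT}$.
\end{proof}

\section{Realization of the matrix in a cube complex}

In this section we encode the cokernel of $\bT$ in the homology of a cube complex. For a countable group $\pi$, let $\cR=\cR(\pi)$ be the algebra of operators $x$ affiliated with $L(\pi)$ that satisfy $\tau(|x|^p)<\infty$ for some $p>0$. If $g\in\pi$ has infinite order, then $g-1$ is invertible in $\cR$, because $|\zeta-1|^{-1/2}$ is integrable on the circle. All modules are left modules. For an $m\times n$ matrix $B$ over $\Z\pi$ we write $\coker B:=\cR^n/\cR^mB$. Lemma~\ref{lmm:module} shows that this module detects the positivity of $\alpha(B)$.

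We use two graphs. The graph $\Theta$ has vertices $o,o'$, three edges $\mathsf e_0,\mathsf e_1,\mathsf e_2$ from $o$ to $o'$, a loop $\mathsf y$ at $o$ and a loop $\mathsf y'$ at $o'$. Its fundamental group at $o$ is free on
\[
x_1=\mathsf e_1\mathsf e_0^{-1},\qquad x_2=\mathsf e_2\mathsf e_0^{-1},\qquad y=\mathsf y,\qquad y'=\mathsf e_0\mathsf y'\mathsf e_0^{-1}.
\]
We put $x_0:=1$. The graph $\Xi$ is a rose with petals $\mathsf h_0,\dots,\mathsf h_n$, which represent generators $h_0,\dots,h_n$. The following connected subgraphs are called admissible. Each carries a label, which for now is a formal expression.
\[
\begin{array}{c|c|c}
\text{subgraph}&\text{label}&\text{range}\\\hline
\mathsf e_l\cup\mathsf y\cup\mathsf y'&c_l&l=0,1,2\\
\mathsf e_0\cup\mathsf e_l\cup\mathsf y'&c_0-c_l&l=1,2\\
\mathsf e_0\cup\mathsf e_l\cup\mathsf y&x_lc_0-c_l&l=1,2\\
\mathsf h_0\cup\mathsf h_j&f_j&1\le j\le n\\
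\mathsf h_j\cup\mathsf h_{j'}&f_j-f_{j'}&1\le j,j'\le n,\ j\ne j'
\end{array}
\]
Let $\sX:=\Theta^5\times\Xi$. The copies of $x_1,x_2$ in the five factors $\Theta$ are the ten standard generators of a subgroup $\F_2^5\le\pi_1(\sX)$. An admissible subcomplex of $\sX$ is a product of six admissible subgraphs, and its label is the tensor product of their labels.

Given a finite family $(\sX_\rho)$ of admissible subcomplexes, take a rose with one petal $\mathsf S_\rho$ for each $\rho$ and with vertex $*$. We define
\begin{equation}\label{defZ}
\sZ:=\big(\sX\times\{*\}\big)\cup\bigcup_\rho\big(\sX_\rho\times\mathsf S_\rho\big)\ \subset\ \sX\times\bigvee_\rho\mathsf S_\rho.
\end{equation}
Since $\sZ$ retracts onto $\sX$, the group $\pi:=\pi_1(\sZ)$ contains $\pi_1(\sX)$. From now on $\cR=\cR(\pi)$.

\begin{lemma}\label{lmm:complex}
The cube complex $\sZ$ is nonpositively curved. Let $\mathcal F$ be the free $\cR$-module on the symbols $c_{l_1}\otimes\dots\otimes c_{l_5}\otimes f_j$, and let $\gamma_\rho\in\mathcal F$ be the label of $\sX_\rho$. Then $\mathcal F/\sum_\rho\cR\gamma_\rho$ embeds into the cokernel of the differential $\partial_7$ of $\sZ$.
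\end{lemma}

\begin{proof}
By Gromov's criterion \cite[Theorem II.5.20]{BH}, a finite cube complex is nonpositively curved if its vertex links are flag complexes. Each link in $\sZ$ is a subcomplex of a join of seven discrete sets. Consider a set of pairwise adjacent half-edges in a link. It contains at most one half-edge from each factor. If it contains none from the last factor, it spans a simplex because $\sX$ is a product. If it contains a half-edge of $\mathsf S_\rho$, then the vertex and all the other half-edges lie in $\sX_\rho$. They span a simplex because $\sX_\rho\times\mathsf S_\rho$ is a product. Thus the links are flag.

We now compute homology with local coefficients in $\cR$. For $1\le i\le6$, let $\cR_i\subset\cR$ be the subalgebra generated by the fundamental group of the $i$-th factor of $\sX$ and by the elements $(g-1)^{-1}$ for $g\ne1$ in this group. These six subalgebras commute with each other. With the natural lifts of the cells, the differentials of $\Theta$ and $\Xi$ are
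\[
\partial\mathsf e_l=x_lo'-o,\qquad\partial\mathsf y=(y-1)o,\qquad\partial\mathsf y'=(y'-1)o',\qquad\partial\mathsf h_j=(h_j-1)o_\Xi,
\]
where $o_\Xi$ is the vertex of $\Xi$. Over $\cR_i$ they are surjective. Their kernels are free with bases
\[
c_l:=\mathsf e_l+(y-1)^{-1}\mathsf y-x_l(y'-1)^{-1}\mathsf y',\qquad f_j:=(h_j-1)^{-1}\mathsf h_j-(h_0-1)^{-1}\mathsf h_0.
\]
The differential of an admissible subgraph is also surjective. Comparing the coefficients of the omitted edges shows that its kernel is freely generated by its label. Each of these chain complexes is therefore the direct sum of a contractible complex and a free module in degree one. We take their tensor products over $\C$ and extend scalars along $\cR_1\otimes\dots\otimes\cR_6\to\cR$. This gives
\[
H_6(\sX;\cR)=\mathcal F,\qquad H_6(\sX_\rho;\cR)=\cR\gamma_\rho.
\]

The relative chain complex of $(\sZ,\sX)$ is the direct sum of the chain complexes of the $\sX_\rho$, shifted by one degree. Hence $H_7(\sZ,\sX;\cR)$ is generated by the classes $\gamma_\rho\times\mathsf S_\rho$. Let $t_\rho\in\pi$ be the loop $\mathsf S_\rho$ at the base point. It has infinite order and commutes with $\pi_1(\sX_\rho)$.

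The cycle $\gamma_\rho$ is a combination of cells in the lift of $\sX_\rho$ through the base point, with coefficients that are rational expressions in $\pi_1(\sX_\rho)$. For the label $c_l$ this is seen by writing its last term as $(x_ly'x_l^{-1}-1)^{-1}x_l\mathsf y'$, and for the other labels it is immediate. These coefficients commute with $t_\rho$, so
\[
\partial(\gamma_\rho\times\mathsf S_\rho)=\pm(t_\rho-1)\gamma_\rho.
\]
Since $t_\rho-1$ is invertible, the image of $H_7(\sZ,\sX;\cR)$ in $\mathcal F$ is $\sum_\rho\cR\gamma_\rho$. By the exact sequence of the pair, the quotient embeds into $H_6(\sZ;\cR)$, which is a submodule of $\coker\partial_7$.
\end{proof}

It remains to choose the labels. We break the linear relations given by $\bT$ into elementary ones, as in von Staudt's encoding of arithmetic by incidences.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
We regard $\bT$ as a matrix over $\Z[\F_2^5]$. The $\Z[\F_2^5]$-module presented by $\bT$ has a finite presentation with generators $m_1,\dots,m_r$ in which every relation has one of the forms
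\[
m_j=x\,m_{j'},\qquad m_j=m_{j'}+m_{j''},
\]
where $x$ is a standard generator and the indices may coincide. Indeed, we introduce a new generator for every partial product and every partial sum. Multiplication by $x^{-1}$ and subtraction are the same two relations read in a different order, and $m=0$ is expressed by $m=m+m$.

Write $\bc:=c_0^{\otimes5}$. If $x$ is the copy of $x_l$ in the $i$-th factor, let $\bc_x$ be obtained from $\bc$ by replacing its $i$-th factor with $c_l$. We represent $m_j$ by $\bc\otimes f_j$ for $1\le j\le r$. We give $\Xi$ enough further petals that each relation has its own new symbols $f,f',f''$ among the $f_j$.

For a relation $m_j=xm_{j'}$ we take the five admissible subcomplexes with labels
\[
\bc\otimes(f-f_j),\quad\bc\otimes(f'-f_{j'}),\quad(\bc-\bc_x)\otimes f,\quad(x\bc-\bc_x)\otimes f',\quad\bc_x\otimes(f-f').
\]
The first four eliminate the generators $\bc\otimes f$, $\bc\otimes f'$, $\bc_x\otimes f$ and $\bc_x\otimes f'$. The fifth then becomes $m_j-xm_{j'}$.

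For a relation $m_j=m_{j'}+m_{j''}$ we fix any standard generator $x$ and take the seven labels
\begin{gather*}
\bc\otimes(f-f_j),\qquad\bc\otimes(f'-f_{j'}),\qquad\bc\otimes(f''-f_{j''}),\\
\bc_x\otimes f',\qquad(\bc-\bc_x)\otimes f'',\qquad\bc_x\otimes(f-f''),\qquad(\bc-\bc_x)\otimes(f-f').
\end{gather*}
The first six eliminate the six products of $\bc,\bc_x$ with $f,f',f''$. The seventh then becomes $m_j-m_{j'}-m_{j''}$.

Let $\sZ$ be the complex \eqref{defZ} for this family. The remaining generators of $\mathcal F$ occur in no label. Hence $\mathcal F/\sum_\rho\cR\gamma_\rho$ is the direct sum of $\coker\bT$ and a free module. By Lemma~\ref{lmm:complex}, $\sZ$ is nonpositively curved and $\coker\bT$ embeds into $\coker\partial_7$.

Suppose that $\alpha_7(\sZ)>0$. By Lemma~\ref{lmm:module}(i), $\coker\bT$ then embeds into a free module. Lemma~\ref{lmm:module}(ii) gives $\alpha(\bT)>0$, which contradicts Theorem~\ref{thm:matrix}.
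\end{proof}

\appendix

\section{Linearization}\label{app:lin}

We use the standard device of introducing one unknown for each factor of a rational expression. Let $G:=\Gamma\times\Gamma\times\langle z\rangle$ and $\sigma:=2-z-z^{-1}\in\Z G$. Fourier transform in the last factor identifies an element of $\Z G$ with a function of $z$ on the unit circle that takes values in $\cM\,\bar\otimes\,\cM$. By \eqref{defT} we can write
\[
\sigma^{-1}X_i\otimes X_i^*=\beta_{i,r}^{-1}\kappa_{i,r}\cdots\beta_{i,1}^{-1}\kappa_{i,1},\qquad i=1,2,
\]
with a fixed $r$ and with $\beta_{i,j},\kappa_{i,j}\in\Z G$. Each $\beta_{i,j}$ is one of
\[
1,\qquad\sigma,\qquad\sigma^{200}+2-a-a^{-1},\qquad\sigma^{200}+2-b-b^{-1},\qquad4-g_1u_1-g_2u_2,
\]
or the adjoint of the last element, taken in one of the two copies of $\Gamma$. In particular $\beta_{i,j}$ is boundedly invertible at each $z\ne1$. Let $\bT$ be the square matrix of size $2r+1$ that sends $\big(\xi,(\xi_{i,j})_{1\le i\le2,\,1\le j\le r}\big)$ to
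\[
\Big(\xi-\xi_{1,r}-\xi_{2,r},\ \big(\beta_{i,j}\xi_{i,j}-\kappa_{i,j}\xi_{i,j-1}\big)_{i,j}\Big),\qquad\xi_{i,0}:=\xi.
\]
Since $\F_3\le\F_2$, it is also a matrix over $\Z[\F_2^4\times\Z]$.

\begin{lemma}\label{lmm:lin}
If $T_\sigma$ is injective for all $\sigma>0$, then $\bT$ is injective. Moreover, with $dz$ the Haar measure on the circle,
\[
F_{\bT}(\eps)\ge\int F_{T_{|1-z|^2}}(\eps)\,dz.
\]
\end{lemma}

\begin{proof}
Fix $z\ne1$ and let $\sigma=|1-z|^2$. For each $\xi$ there is a unique choice of the $\xi_{i,j}$ for which the last $2r$ components of the image under $\bT(z)$ vanish. The resulting vector has norm at least $\|\xi\|$, and its image is $(T_\sigma\xi,0)$. Thus the kernels of $\bT(z)$ and $T_\sigma$ are isomorphic, and $F_{\bT(z)}\ge F_{T_\sigma}$ by \eqref{minmax}. Both claims follow from $F_{\bT}=\int F_{\bT(z)}\,dz$.
\end{proof}

\section{Finite von Neumann algebras}\label{app:facts}

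We list the facts about a von Neumann algebra with a faithful normal tracial state that were used above. By \cite[Lemma 2.5 and Section 4]{FK},
\[
\nu(x+y)\le\nu(x)+\nu(y),\qquad\nu(x^*)=\nu(x),\qquad\nu(yxy')\le\|y\|^{1/4}\|y'\|^{1/4}\nu(x).
\]
The spectral theorem gives $\nu(x)\le\|x\|^{1/4}\rk x$ and $\nu(x\otimes y)=\nu(x)\nu(y)$. Cutting the spectrum of $|x|$ at $r>0$ gives a decomposition
\begin{equation}\label{cheb}
x=x'+x'',\qquad\|x'\|\le r,\qquad\rk x''\le r^{-1/4}\nu(x).
\end{equation}
If $p$ is a projection in the algebra and $\|x\xi\|\le\eps\|\xi\|$ on the range of $p$, then $p\wedge\ind(|x|>\eps)=0$. Hence
\begin{equation}\label{minmax}
F_x(\eps)\ge\tau(p).
\end{equation}
The same holds for matrices, with the unnormalized trace.

The affiliated operators form a $*$-algebra, over which every injective square matrix is invertible \cite[Chapter 8]{LuckBook}. The set $\cR$ is a subalgebra of it, by the H\"older inequality and the subadditivity of $x\mapsto\tau(|x|^p)$ for $0<p\le1$ \cite[Section 4]{FK}. The last lemma is a simple instance of the module theoretic view of Novikov--Shubin invariants, for which see \cite{LRS}.

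\begin{lemma}\label{lmm:module}
Let $B$ be an $m\times n$ matrix over $\Z\pi$.
\begin{enumerate}
\item[(i)] If $\alpha(B)>0$, then $\coker B$ embeds into $\cR^n$.
\item[(ii)] If $B$ is square and injective on $\ell^2$, and $\coker B$ embeds into a free $\cR$-module, then $\alpha(B)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B^+$ be the Moore--Penrose inverse of $B$, which is a matrix of affiliated operators. The trace of $|B^+|^p$ equals $\int_{(0,\infty)}\eps^{-p}\,dF_B(\eps)$. Hence $\alpha(B)>0$ if and only if $B^+$ has entries in $\cR$.

In case (i), the map $\xi\mapsto\xi(1-B^+B)$ is an endomorphism of $\cR^n$. Its kernel is $\cR^mB$, because $BB^+B=B$.

In case (ii), a homomorphism $\coker B\to\cR$ is given by a column $\eta$ over $\cR$ with $B\eta=0$. Since $B$ is invertible over the affiliated operators, $\eta=0$. A submodule of a free module that has no nonzero homomorphism to $\cR$ is zero, so $\coker B=0$. Thus $B$ has a left inverse over $\cR$, and this inverse is $B^+$.
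\end{proof}

\end{document}
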